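\documentclass[leqno,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{{\mathbb R}}
\def\G{{\cal G}}
\let\lx\lessapprox
\let\gx\gtrapprox

\title{The optimal exponent for pinned distances in homogeneous sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\geq 3$ and $\varepsilon>0$, almost every point of a
homogeneous set of $n$ points in $\R^d$ is shown to have at least
$n^{2/d-\varepsilon}$ distinct distances to the other points. The
exponent $2/d$ is best possible. The main case is three-space, where
the exponent $.6091$ of Solymosi and T\'oth is raised to $2/3$.
\end{abstract}

\section{Introduction\label{sec:intro}}

In 1946, Erd\H os~\cite{E} asked how few distinct distances $n$ points
in $\R^d$ can determine. For $d\geq3$, the integer grid determines
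$\Theta(n^{2/d})$ distances, and he conjectured that no set does
essentially better. The {\em pinned} form of the problem asks for a
single point of the set, the {\em pin}, that has this many distances
to the other points.

In the plane, Guth and Katz~\cite{GK} proved that there are always
$\Omega(n/\log n)$ distances, and a recent preprint of
OpenAI~\cite{O2} gives $n^{1-\varepsilon}$ distances from almost every
pin. In higher dimensions, after the work of Aronov et al.~\cite{APST}
and of Solymosi and Vu~\cite{SV2}, the bound $n^{2/3-o(1)}$ in $\R^3$
was obtained by Tidor, Yu, and Zakharov~\cite{TYZ}. A second preprint
of OpenAI~\cite{O1} gives $\Omega(n^{2/d})$ for all $d\geq3$. These
last two bounds count all distances of the set, and they do not
provide a pin.

A set of $n$ points in $\R^d$ is {\em homogeneous} if it lies in a
cube of volume $n$ and has $O(1)$ points in each unit cube. Improving
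on Iosevich~\cite{I} and on Solymosi and Vu~\cite{SV1}, Solymosi and
T\'oth~\cite{ST} showed that such a set has a pin with
$n^{2d/(d^2+1)-o(1)}$ distances, and with $\Omega(n^{53/87})$
distances if $d=3$. For $d\geq 3$, we know of no better published
bounds for pins in homogeneous sets. In this paper, we determine the
correct exponent.

\begin{theorem}\label{thm:main}
For every $d\geq3$ and $\varepsilon>0$, there is a $\delta>0$ with the
following property. If $P$ is a homogeneous set of $n$ points in
$\R^d$ and $n$ is sufficiently large, then all but at most
$n^{1-\delta}$ points of $P$ have at least
$$n^{\frac2d-\varepsilon}$$
distinct distances to the other points of $P$.
\end{theorem}

For $d=3,4$, and $5$, the exponents $.6091$, $.4705$, and $.3846$
of~\cite{ST} become $2/3$, $1/2$, and $2/5$. The grid shows that they
cannot be increased. Our proof does not remove the factor
$n^{-\varepsilon}$, and it uses homogeneity throughout.

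As in~\cite{ST}, we count isosceles triangles by means of bisectors
that contain many points. We also bound the number of pairs of
segments with a common bisector. This is the bisector energy of Lund,
Sheffer, and de Zeeuw~\cite{LSZ}, which Hanson, Lund, and
Roche-Newton~\cite{HLR} applied to pinned distances. Our energy bound
settles $d\geq4$ in a few lines, but for $d=3$ it is too weak by a
factor of $n^{1/6}$. The main new ingredient is a bound for pairs of
{\em triangles} with the same three bisectors. Such triangles already
appear in~\cite[Section~4]{ST}, after projection to a sphere around a
pin. We count them in space, by induction on their distance from each
other.

Section~\ref{sec:pairs} treats segments and Section~\ref{sec:tri}
treats triangles. Theorem~\ref{thm:main} is proved for $d\geq4$ in
Section~\ref{sec:high}, and for $d=3$ in Section~\ref{sec:3D}.

\section{Segments with a common bisector\label{sec:pairs}}

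From now on, $N$ is large and $P\subset[0,N]^d$ is {\em separated},
that is, its points are at distance at least $1$ from each other. We
write $X\lesssim Y$ for $X=O(Y)$, and $X\approx Y$ for $X=\Theta(Y)$.
We write $X\lx Y$ if $X=O_\eta(N^\eta Y)$ for every $\eta>0$.
Hyperplanes count as spheres. We use two known results. The first is
the hyperplane case of~\cite[Lemma~5]{ST}.

\begin{lemma}[Solymosi \& T\'oth]\label{lem:rich}
A separated set in a cube of side $\ell\geq1$ in $\R^d$ spans
$O(\ell^{d^2}/m^{d+1})$ hyperplanes that contain at least $m$ of its
points.
\end{lemma}

A $(d-2)$-flat contains $O(\ell^{d-2})$ points of such a set. We use
the lemma only for much larger $m$, when every hyperplane with $m$
points is spanned.

\begin{theorem}[Szemer\'edi \& Trotter~\cite{SzT}]\label{thm:SzT}
For at most $M$ points in a real projective space and
$2\leq k\leq2\sqrt M$, there are $O(M^2/k^3)$ lines that contain at
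least $k$ of the points.
\end{theorem}

Lift each point $p$ to $\tilde p=(p,|p|^2)\in\R^{d+1}$. The bisector
of $pq$ has the equation $2x\cdot(p-q)=|p|^2-|q|^2$, and we orient it
by $p-q$. Thus $pq$ and $p'q'$ have the same oriented bisector if and
only if $\tilde p'-\tilde q'=\lambda(\tilde p-\tilde q)$ with
$\lambda>0$. Let $\G$ be the set of maps $g(y)=\lambda_gy+z$ of
$\R^{d+1}$, other than the identity, such that
$\frac12\leq\lambda_g\leq2$ and
$$C_g=\{p\in P: g(\tilde p)\mbox{ is the lift of a point of }P\}$$
has at least two elements. For $p\in C_g$, we denote that point of $P$
by $gp$. Two distinct ordered segments with the same oriented
bisector, whose lengths differ by a factor of at most $2$, are of the
form $(p,q)$ and $(gp,gq)$ for a unique $g\in\G$.

If $z=(z',z'')$, then the points of $C_g$ satisfy the nontrivial
equation $|\lambda_gp+z'|^2=\lambda_g|p|^2+z''$. Hence {\em $C_g$ lies
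on a sphere}. For $p,q\in C_g$, the reflection that exchanges $p$ and
$q$ also exchanges $gp$ and $gq$. Hence $|gp-p|$ is the same for all
$p\in C_g$, and we denote it by $|g|$.

The next lemma counts intersection points of certain lines in
$\R^{d+1}$. General bounds of this kind are due to Guth and
Zahl~\cite{GZ} and Walsh~\cite{W}. In our case, separation allows a
short direct proof.

\begin{lemma}\label{lem:det}
Let $h,c\geq1$. There are $O(N^dhc^{d+1})$ pairs $(g,p)$ such that
$|g|\leq c$, $p\in C_g$, and $C_g$ has another point within distance
$h$ of $p$.
\end{lemma}

\begin{proof}
Cover space by boundedly overlapping cubes $X$ of side $O(h)$, so that
each segment of length at most $h$ lies in one of them. Fix $X$, and
let $S$ be the set of pairs $(p,p')\in P^2$ with $p\in X$ and
$|p'-p|\leq c$. The sizes of these sets add up to $O(N^dc^d)$. So it
suffices to show that the numbers $|C_g\cap X|$ that are at least $2$,
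for $|g|\leq c$, add up to $O(hc|S|)$.

For $i=(p,p')\in S$, put $y_i(t)=p+t(p'-p)$. For $t_0=1/(4c)$, the
points $y_i(t_0)$ are $t_0$-separated and lie in a cube of side
$h'=O(h)$. For odd $D$, the function
$\psi(\tau)=\sin(D\arcsin\tau)/(D\tau)$ is a polynomial of degree
$D-1$, with $\psi(0)=1$ and $|\psi(\tau)|\leq\min(1,|D\tau|^{-1})$ on
$[-1,1]$. Put
$$f_i(y)=\prod_{k=1}^d\psi\big((y-y_i(t_0))_k/h'\big)^{d+1}.$$
Then $\sum_{j\neq i}|f_i(y_j(t_0))|\lesssim(hc/D)^{d+1}$. For a
suitable $D=O(hc)$, the matrix $(f_i(y_j(t)))_{i,j\in S}$ is therefore
strictly diagonally dominant at $t_0$. Its determinant is a nonzero
polynomial in $t$ of degree $O(hc|S|)$, and it vanishes at each $t$ to
order at least the corank of the matrix.

For fixed $\lambda_g=\lambda$, the pair $(p,gp)$ determines $g$. So
$\lambda=1$ contributes at most $|S|$. If $\lambda\neq1$ and
$t=1/(1-\lambda)$, then $y_{(p,gp)}(t)=t(gp-\lambda p)$ is constant on
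$C_g$, and the corresponding columns coincide. So $\lambda$
contributes at most twice the corank at $t$. Summing over $\lambda$
proves the lemma.
\end{proof}

Let $T(h,c)$ be the number of triples $(g,p,q)$ with $|g|\leq c$,
$p,q\in C_g$, and $0<|p-q|\leq h$.

\begin{lemma}\label{lem:trap}
Put $\gamma=\frac12$ if $d=3$, and $\gamma=1$ if $d\geq4$. For
$1\leq h\lesssim c\lesssim N$,
$$T(h,c)\lx N^d(ch)^{d-1}h^{1-\gamma}.$$
\end{lemma}

\begin{proof}
Let $T(h,c,\omega)$ count the triples that also satisfy
$|\lambda_g-1|\leq\omega$. We first show that for
$c\geq c'\geq\omega'h$ and $1\geq\omega\geq\omega'>0$,
\begin{equation}\label{eq:glue}
T(h,c,\omega)\lesssim\Big(\frac c{c'}\Big)^{d-1}\frac\omega{\omega'}
\,\big(N^dh^d+T(2h,c',\omega')\big).
\end{equation}
Sort the $O(N^dh^d)$ ordered segments of length at most $2h$ into
bins. Segments in a bin have the same oriented bisector, their
midpoints lie in a cell of diameter $c'/10$ of this bisector, and the
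logarithms of their lengths lie in an interval of length $\omega'/10$.
Two distinct segments in a bin are counted by $T(2h,c',\omega')$. The
triples on the left of~(\ref{eq:glue}) relate each bin to
$O((c/c')^{d-1}\omega/\omega')$ bins, so (\ref{eq:glue}) follows from
the Cauchy--Schwarz inequality.

Next, let $Q\geq2$. Inside a cube of side $h$, a sphere meets
$O(Q^{d-1})$ grid cubes of diameter $h/Q$. Apply Cauchy--Schwarz to
the points of $C_g$ that have another point of $C_g$ within distance
$2h$, and sum over $g$. By Lemma~\ref{lem:det},
\begin{equation}\label{eq:shrink}
T(2h,c,\omega)\lesssim Q^{d-1}\big(T(h/Q,c,\omega)+N^dhc^{d+1}\big).
\end{equation}

Fix $h_0\geq1$ and $\omega=h_0^{\gamma-1}$. For $h\leq h_0$, let
$\tau(h)$ be the supremum of $T(h,c,\omega)/(N^d(ch)^{d-1})$ over
$c\geq h^\gamma$. It is zero for $h<1$. For $h\geq1$, use
(\ref{eq:glue}) with $c'=h^\gamma$ and $\omega'=\omega$, and then
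use~(\ref{eq:shrink}). Since $\gamma(d-1)\geq1$ and $2\gamma\leq d-2$,
we get
$$\tau(h)\leq A\tau(h/Q)+AQ^{d-1},$$
where $A$ does not depend on $Q$. As $Q$ may be any large constant,
$\tau(h_0)\lx1$. Finally, for the $h$ and $c$ of the lemma, we may
assume $c\geq2h$ by monotonicity. Take $h_0=2h$, and
apply~(\ref{eq:glue}) with $c'=c$, $\omega=1$, and
$\omega'=h_0^{\gamma-1}$.
\end{proof}

\section{Triangles with common bisectors\label{sec:tri}}

In this section $d=3$, and triangles are nondegenerate and have their
vertices in $P$. The three bisectors of a triangle meet in a line, its
{\em axis}. If two triangles have the same three bisectors, then their
lifts have parallel sides, and so the lifts are homothetic.

The {\em shape} of a triangle is $\sigma=(a,u,\theta)$, where $a$ is
the length of the longest side, $u$ is that of the shortest side, and
$\theta$ is the sine of the largest angle, each rounded down to a
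power of $2$. We call one shortest side {\em short}, the opposite
vertex the {\em apex}, and the other two sides {\em long}. Put
$$\xi=\frac au,\qquad R=\frac a\theta,\qquad
\Phi(\sigma)=\theta ua^3+\frac{ua^{5/2}}\theta.$$
The circumradius is $\approx R$. The angles at the short side have
sines $\approx\theta$, and the angle at the apex has sine
$\approx\theta/\xi$. Let $B(\sigma,c)$ be the number of pairs
$(g,\Delta)$ such that $|g|\leq c$ and $\Delta$ is a triangle of shape
$\sigma$ in $C_g$.

\begin{theorem}\label{thm:tri}
For every shape $\sigma$ and $a\leq c\leq2N$, we have
$B(\sigma,c)\lx N^3c\,\Phi(\sigma)$.
\end{theorem}

Let $b(c)$ be the supremum of $B(\sigma,c)/(N^3c\,\Phi(\sigma))$ over
the shapes with $a\leq c$, and let $b(c)=0$ for $c<1$. We need to show
that $b(c)\lx1$.

If nonnegative weights are given to triangles of one shape, then the
{\em long load} of a segment is the total weight of the triangles
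having it as a long side. The {\em short load} is defined likewise.
The weighting is {\em sparse} if all long loads are at most $1$ and
all short loads are at most $\xi^2$. Lemma~\ref{lem:sparse} below
gives the induction step for sparse weightings, and
Lemma~\ref{lem:select} reduces the general case to this one.

\begin{lemma}\label{lem:pencil}
Let $S$ and $S'$ be sets of at most $M$ and $M'$ planes, where
$M,M'\leq N^{O(1)}$. We can assign at most two lines to each plane so
that there are
$$\lx M^{3/2}M'^{1/2}+M^{4/3}M'^{2/3}$$
triples of distinct planes in $S\times S\times S'$ with a common line
that is assigned to none of the three.
\end{lemma}

\begin{proof}
Dualize, so that planes with a common line become collinear points.
Call a line heavy if it has more than $2\sqrt M$ points of $S$. By
inclusion--exclusion, there are at most $\sqrt M$ heavy lines. If a
point of $S$ lies on exactly one heavy line, assign this line to it.
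Every line now has at most $2\sqrt M$ points of $S$ to which it is not
assigned. Do the same for $S'$.

Let $L$ be the number of lines having $\approx k$ such points of $S$
and $\approx k'$ such points of $S'$, where $k\geq2$ and $k'\geq1$ are
powers of $2$. Theorem~\ref{thm:SzT} gives $L\lesssim M^2/k^3$. If
$k'\geq2$, then also $L\lesssim M'^2/k'^3$, whence
$Lk^2k'\lesssim M^{4/3}M'^{2/3}$. If $k'=1$, we use that each point of
$S'$ lies on $O(M/k)$ of the lines. Then $L\lesssim MM'/k$, whence
$Lk^2\lesssim M^{3/2}M'^{1/2}$.
\end{proof}

Call a triangle {\em exceptional at} a side if its axis is assigned to
the bisector of that side. The axis and one vertex determine the
circumcircle. Hence only $O(a)$ triangles of diameter $O(a)$ are
exceptional at a given segment.

\begin{lemma}\label{lem:sparse}
Let $\sigma$ be a shape, $Q\geq2$, and $AQR\leq c\leq2N$, where $A$ is
a large constant. For every $g$ with $|g|\leq c$, take a sparse
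weighting of the triangles of shape $\sigma$ in $C_g$. Then the sum of
all weights is
$$\lx N^3c\,\Phi(\sigma)\big(Q^2+b(c/Q)\big).$$
\end{lemma}

\begin{proof}
Cover $[0,N]^3$ by $O(N^3/c^3)$ boundedly overlapping cubes $X$ of
side $O(c)$, so that each weighted triangle $\Delta$ lies in one of
them together with its image $g\Delta$. Fix $X$, and consider the
triangles in $X$ whose shape parameters are within a factor of $2$ of
those of $\sigma$. Divide them into {\em families}, two triangles
being in the same family if their lifts are homothetic with positive
ratio. A triple of planes belongs to $O(1)$ families.

The circumcenters of a family lie on its axis. Cut the relevant part
of the axis into $O(Q)$ intervals of length $c/(2Q)$. Two members of
equal shape with circumcenters in the same interval are related by
some $g\in\G$ with $|g|\leq c/(2Q)+O(R)\leq c/Q$. A family of size
$F\geq AQ$ has $\gtrsim F^2/Q$ such pairs. Each weight is at most $1$,
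so these families, over all cubes $X$, contribute
$O(Q\cdot N^3(c/Q)\Phi(\sigma)b(c/Q))$.

Put $\Psi=c^4\Phi(\sigma)$. It remains to show that the smaller
families of $X$ contribute $\lx Q^2\Psi$. Let $S$ be the set of planes
that bisect at least $\Psi/(c^3a^3)$ of the $O(c^3a^3)$ segments of
length at most $4a$ in $X$. Let $S'$ be the set of planes that bisect
at least $\Psi/(\xi^2c^3u^3)$ of the $O(c^3u^3)$ segments of length at
most $4u$ in $X$. Thus $|S'|\lesssim\xi^2c^6u^6/\Psi$. A side and its
image determine $g$. By sparsity, the pairs $(g,\Delta)$ with a long
side whose bisector is not in $S$, or a short side whose bisector is
not in $S'$, have total weight $O(\Psi)$. A small family contributes
$O(Q^2)$, so it suffices to show that the remaining triangles lie in
$\lx\Psi$ families.

Put $\bar\theta=\max(\theta,a^{-1/4})$ and
$\alpha=\bar\theta\xi^{-2/3}$. Then $\alpha a\geq1$ and
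$\Psi\geq\bar\theta c^4a^4/\xi$. Represent a plane
$e\cdot(x-x_0)=ct$, where $x_0$ is the center of $X$ and $|e|=1$, by
$\pm(e,t)$. The axis of a triangle passes within $O(c)$ of $x_0$.
Hence the bisectors of its long sides are $O(\theta/\xi)=O(\alpha)$
apart in this parameter space, and the third bisector is within
$O(\bar\theta)$ of them. Cover the planes meeting $X$ by
$\approx\alpha^{-3}$ boundedly overlapping balls of radius
$O(\alpha)$, so that the first two bisectors always lie in a common
ball.

If the bisector of a segment of length at most $4a$ lies in a given
ball, then the direction of the segment is known up to $O(\alpha)$,
and its midpoint lies in a slab of thickness $O(\alpha c)$. Since
$\alpha a\geq1$, there are $O(\alpha^3c^3a^3)$ such segments in $X$.
So each ball has $O(M)$ planes of $S$, where $M=\alpha^3c^6a^6/\Psi$.
Each plane is within $O(\bar\theta)$ of
$O((\bar\theta/\alpha)^3)=O(\xi^2)$ balls. So the average number of
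planes of $S'$ within this distance of a ball is
$O(\alpha^3\xi^2|S'|)=O(M/\xi^2)$.

Apply Lemma~\ref{lem:pencil} to each ball. By concavity in $M'$, the
number of families of nonexceptional triangles is
$$\lx\frac{M^2}{\alpha^3\xi}
=\frac{(\bar\theta c^4a^4/\xi)^3}{\Psi^2}\leq\Psi.$$
The number of exceptional triangles is
$O(a(c^3a^3+\xi^2c^3u^3))=O(c^3a^4)$. This is $O(\Psi)$, because
$c\,\Phi(\sigma)\geq R\theta ua^3\geq a^4$.
\end{proof}

The {\em value} of a weighted set of triangles is the sum of their
weights, each divided by $\Phi$ of the shape of the triangle. Primed
letters refer to the shape $\sigma'$.

\begin{lemma}\label{lem:select}
Let $C\subset P$ lie on a sphere, and let $\sigma$ be a shape with
$\theta\geq N^{-20}$. Let $V>0$ be the value of all triangles of shape
$\sigma$ in $C$, taken with weight $1$. Let $W=\sum|p-q|^{-5/2}$,
summed over the pairs of distinct points of $C$ at distance at most
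$A_0a$, where $A_0$ is a large constant. Then there is a shape
$\sigma'$ with $\theta'\geq N^{-22}$ such that
\begin{itemize}
\item[(i)] some sparse weighting of the triangles of shape $\sigma'$
in $C$ has value $\gx V$;
\item[(ii)] $VR'\lx W$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. In this proof, constants may depend on $\eta$,
and $\lx$ also absorbs factors $N^{O(\eta)}$. This suffices since
$\eta$ is arbitrary. The triangles we construct will have
$\theta'\gtrsim\theta/\xi$, so they have $O(\log^3N)$ shapes, and we
may keep the shape of largest value. It is enough to obtain loads
$\lx1$ and $\lx\xi'^2$, since we can then rescale the weights.

If the short loads are even $\lx\xi'$, then (ii) follows from (i).
Indeed, the total weight is then $\lx\xi'u'^{5/2}W$, while
$R'/\Phi(\sigma')\leq(u'a'^{3/2})^{-1}$.

\smallskip
{\bf Step 1. Boxes.} Take a maximal $\theta$-separated set of
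directions. For each of them and each $L\in\{a,u\}$, cover space by
boundedly overlapping congruent boxes of dimensions
$\approx L\times\theta L\times\theta L$, whose length is in this
direction. The boxes are {\em long} for $L=a$ and {\em short} for
$L=u$. With suitable constants, we can assign to each triangle of
shape $\sigma$ in $C$ a long box containing it and a parallel short
box containing its short side. All its sides are within angle
$O(\theta)$ of their direction. Discard the unassigned boxes. As $C$
lies on a sphere, a long box meets $O(\xi^2)$ parallel short boxes.

The sphere has radius $\gtrsim a/\theta$. Hence the direction of a box
is within $O(\theta)$ of the tangent plane at every point of $C$ in
the box. Consequently, for $\beta\geq\theta$:
\begin{equation}\label{eq:overlap}
\parbox{.8\textwidth}{each point of $C$ lies in $O(\beta/\theta)$
boxes whose direction is within angle $\beta$ of a given direction.}
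\end{equation}
In particular, a point lies in $O(1/\theta)$ boxes, and a segment of
length $t$ lies in $O(L/t)$ boxes of length $\approx L$. Put
$\phi(L)=\theta L^4+L^{7/2}/\theta$, so that
\begin{equation}\label{eq:phi}
\Phi(\sigma)=\phi(a)/\xi\geq\xi^{5/2}\phi(u).
\end{equation}

{\bf Step 2. Parts.} Fix a box $U$ of length $\approx L$. For
$r\in C\cap U$, let $r^*$ be a nearest other point of $C\cap U$. Each
point is $r^*$ for $O(1)$ points $r$. We attach three powers of $2$ to
$r$. Let $v\leq|r-r^*|<2v$. Let $\beta$ be the smallest power of $2$
that is at least $\theta$ and at least the sine of the angle between
$rr^*$ and the direction of $U$. Note that $\beta v\lesssim\theta L$.

The third parameter comes from a stopping argument of the kind used by
Katz and Tao~\cite{KT}. The points with a given $v$ are $v$-separated.
For $\rho=v,2v,4v,\ldots$ in turn, whenever a dyadic cube of side
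$\rho$ contains at least $A_1(\rho/v)^{1+\eta}$ of the remaining ones,
remove them as a {\em cluster} with parameter $\rho$. Points that are
never removed have $\rho=\infty$. By construction, for
$v\leq t\leq\rho$:
\begin{equation}\label{eq:KT}
\parbox{.8\textwidth}{a cube of side $t$ has
$O(A_1(t/v)^{1+\eta})$ points with parameters $v,\rho$.}
\end{equation}
So the $\zeta\rho$-neighborhood of a line contains an $O(\zeta^\eta)$
fraction of a cluster, if $\zeta\rho\geq v$. Choose the constant
$\zeta$ to make this fraction at most $\frac12$. A cluster has
$O((\rho/v)^3)$ points, so a large constant $A_1$ forces
$\zeta\rho\geq6v$.

The points of $C\cap U$ with the same $(v,\beta,\rho)$ form a {\em
part}. There are $\lx1$ parts in $U$. A part with $k$ points is {\em
small} if $k\leq N^{4\eta}$. It is {\em aligned} if it is not small
and
\begin{equation}\label{eq:aligned}
\beta vk\leq N^{3\eta}\theta L.
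\end{equation}
Otherwise it is {\em spread}. In an aligned part we have $v\lx L/k$,
$v\leq N^{-\eta}L$, and $\beta v\leq\theta L$. By~(\ref{eq:overlap}),
a segment is $rr^*$ for $\lx L/(kv)$ aligned parts of size
$\approx k$ in boxes of length $\approx L$.

\smallskip
{\bf Step 3. Spread parts.} Fix $L\in\{a,u\}$. For each spread part of
size $k$, we construct weighted triangles of value $\gx k^3/\phi(L)$.
Over all these parts together, the loads for each shape will be $\lx1$
and $\lx\xi'$.

Suppose that $\rho\leq\theta L$. Inside $U$, the sphere meets
$O(\theta L^2/\rho^2)$ dyadic cubes of side $\rho$, so
$k\lx\theta L^2/(\rho v)$ by~(\ref{eq:KT}). For each $r$ in the part,
take $\rho/v$ points $p$ of its cluster at distance at least
$\zeta\rho$ from the line $rr^*$. Give $prr^*$ weight $\theta$. Its
shape is $\approx(\rho,v,1)$, so the value is
$\gtrsim k\theta/(\rho v)^2\gx k^3/\phi(L)$. In one box, a segment is
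a long side of $O(1)$ of these triangles, and the short side of
$O(\rho/v)$. It lies in $O(1/\theta)$ boxes, so the loads are as
claimed.

Suppose that $\rho>\theta L$. By~(\ref{eq:KT}), a slice of $U$ of
length $t\gtrsim\max(\theta L,v)$ has $O(N^\eta t/v)$ points of the
part. In particular $kv\lesssim N^\eta L$. As (\ref{eq:aligned})
fails, $\beta>\theta$, so the angle of $rr^*$ with the direction of
$U$ is $\approx\beta$. Put
$J=\lceil N^{2\eta}\theta L/(\beta v)\rceil\leq k/4$, and order the
part along $U$. For at least $k/2$ points $r$, the next $J$ points
exist and follow $r$ within distance $t\approx JL/k$, measured along
$U$. For a large constant $A_2$, at most $J/2$ of them do so within
$A_2\theta L/\beta$. For each of the others, $p$, the line $rp$ is
within angle $O(\beta/A_2)$ of the direction of $U$. So $prr^*$ has
shape $\approx(a',v,\beta)$, where $a'\approx|r-p|\lesssim t\lesssim L$.
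Give it weight $a'/L$. The value obtained from one point $r$ is
$$\gtrsim\frac J{L\beta vt^2+Lvt^{3/2}/\beta}\gx\frac{k^2}{\phi(L)}.$$
Here we used $J\beta v\lx\theta L$ for the first term of the
denominator, and $v\lx L/k$ and $\beta\geq\theta$ for the second. A
long side lies in $O(L/a')$ boxes, so its load is $\lx1$.
By~(\ref{eq:overlap}), a short load is
$\lx(\beta/\theta)Ja'/L\lx a'/v$.

\smallskip
{\bf Step 4. Reduction to small and aligned parts.} Consider a
triangle $pqr$ of shape $\sigma$ with apex $p$. Let $D_p$ be the part
of $p$ in its long box, and let $D_q,D_r$ be the parts of $q,r$ in its
short box. We keep triangles of value $\gx V$ for which these parts
have fixed types, and fixed sizes $\approx k_p,k_q,k_r$ with
$k_q\leq k_r$. There are $\lx k_pk_r^2$ triangles with a given $D_r$,
and $\lx\xi^2k_pk_r^2$ with a given $D_p$. Summing over the parts that
occur, (\ref{eq:phi}) gives
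$$V\lx\sum_{D_r}\frac{k_r^3}{\phi(u)}\ \mbox{ if }k_p\leq\xi^2k_r,
\qquad
V\lx\sum_{D_p}\frac{k_p^3}{\phi(a)}\ \mbox{ if }k_p\geq\xi^{3/2}k_r.$$
If one of these bounds applies and its parts are spread, Step~3
finishes the proof. Assume that this is not so. We claim that
\begin{equation}\label{eq:witness}
VR\lx W.
\end{equation}
Since $R/\Phi(\sigma)\leq\xi a^{-5/2}$, the same counts give
$VR\lx\sum_Dk^3L^{-5/2}$. Here $(D,k,L)$ is $(D_r,k_r,u)$ if
$k_p<\xi^{3/2}k_r$, and $(D_p,k_p,a)$ otherwise. The parts $D$ are
small or aligned. Every box contains a segment of $C$ of length
$\approx L$, and this segment lies in $O(1)$ boxes. This proves
(\ref{eq:witness}) for small parts. For aligned parts, charge
$k^2L^{-5/2}$ to each segment joining a point of $D$ to its nearest
neighbor. A segment of length $\approx v$ receives
$\lx kL^{-3/2}/v\lx v^{-5/2}$ in all, and (\ref{eq:witness}) follows
again.

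\smallskip
{\bf Step 5. The remaining cases.} We use repeatedly that a side of
one of our triangles determines its two boxes up to $O(1)$ choices.

{\em Case 1: $k_p\leq\xi^2k_r$ and $D_r$ is small, or
$k_p>\xi^2k_r$ and $D_p$ is small.} Then $k_q,k_r\lx1$ and
$k_p\lx\xi^2$. The triangles themselves satisfy (i), and
(\ref{eq:witness}) is (ii).

{\em Case 2: $k_p\leq\xi^2k_r$ and $D_r$ is aligned.} Let $v,\beta$ be
the parameters of $D_r$. The lines $rp$ and $rq$ form an angle
$\approx\theta$. So for some $w\in\{p,q\}$, the lines $rw$ and $rr^*$
form an angle $\approx\theta'$, where
$\theta\lesssim\theta'\lesssim\beta$. Replace $pqr$ by $wrr^*$, and
give each distinct new triangle weight $1$. Its shape is
$\sigma'\approx(a',v,\theta')$, with $a'\approx a$ if $w=p$, and
$a'\approx u$ if $w=q$. By (\ref{eq:aligned}) and (\ref{eq:phi}),
$$\Phi(\sigma')\lx\frac{\Phi(\sigma)}{k_r}\ \mbox{ if }w=p,\qquad
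\Phi(\sigma')\lx\frac{\phi(u)}{k_r}\leq\frac{\Phi(\sigma)}{k_p}
\ \mbox{ if }w=q.$$
A new triangle comes from $\lx k_q$ old ones with $w=p$, and from
$\lx k_p$ with $w=q$. So the new value is $\gx V$. Both long sides of
$wrr^*$ are within angle $O(\theta)$ of the direction of the box, so
the long loads are $\lx1$ by~(\ref{eq:overlap}). The segment $rr^*$
arises in $\lx u/(k_rv)$ boxes. Its load is therefore
$\lx k_pu/(k_rv)\leq(a/v)^2$ for $w=p$, and $\lx u/v$ for $w=q$. This
gives (i). Since $R'\lesssim R$, (\ref{eq:witness}) gives (ii).

{\em Case 3: $k_p>\xi^2k_r$ and $D_p$ is aligned.} Let $v,\beta$ be
the parameters of $D_p$. For some $w\in\{q,r\}$, the lines $pw$ and
$pp^*$ form an angle $\approx\theta'$, where
$\theta/\xi\lesssim\theta'\lesssim\beta$. Replace $pqr$ by $wpp^*$,
which has shape $\sigma'\approx(a,v,\theta')$. Then
$$\Phi(\sigma')\lx\xi\phi(a)/k_p=\xi^2\Phi(\sigma)/k_p
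\leq\Phi(\sigma)/k_r.$$
A new triangle comes from $\lx k_r$ old ones, so the new value is
$\gx V$. The long loads are $\lx1$ as in Case~2. The segment $pp^*$
arises in $\lx a/(k_pv)$ boxes, each with $\lx\xi^2k_r<k_p$ choices of
$w$. So the short loads are $\lx a/v\approx\xi'$, which gives both (i)
and (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
Let $a\leq c$ and $Q\geq2$. We may assume that $\theta\geq N^{-20}$,
since otherwise $B(\sigma,c)\leq|P|^6\lesssim\Phi(\sigma)$. Apply
Lemma~\ref{lem:select} to each $C_g$ with $|g|\leq c$ that contains a
triangle of shape $\sigma$. We have
$B(\sigma,c)/\Phi(\sigma)=\sum_gV_g$. Losing a factor $O(\log^3N)$, we
restrict the sum to maps $g$ with the same $\sigma'$.

Suppose that $c<AQR'$. Lemma~\ref{lem:trap} gives
$T(h,c)\lx N^3c^2h^{5/2}$, so $\sum_gW_g\lx N^3c^2$. By (ii),
$\sum_gV_g\lx N^3c^2/R'\lesssim QN^3c$. If $c\geq AQR'$, then (i) and
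Lemma~\ref{lem:sparse} give $\sum_gV_g\lx N^3c(Q^2+b(c/Q))$. Thus, for
every $\eta>0$,
$$b(c)\leq O_\eta(N^\eta)\big(Q^2+b(c/Q)\big).$$
Take $Q=N^{\sqrt\eta}$ and iterate $O(1/\sqrt\eta)$ times. We get
$b(c)=O_\eta(N^{O(\sqrt\eta)})$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} for $d\geq4$\label{sec:high}}

We begin with a reduction for all $d\geq3$. If the theorem fails, then
for some small $\varepsilon>0$ there is a sequence of homogeneous
sets, with $n\to\infty$, in which $n^{1-o(1)}$ points have fewer than
$n^{2/d-\varepsilon}$ distances. A positive fraction of these points
form a separated set $P$. Put $N=n^{1/d}$ and $K=N^\varepsilon$. Along
the sequence, we may assume that
\begin{equation}\label{eq:few}
\parbox{.8\textwidth}{$P\subset[0,N]^d$, $|P|\gx N^d$, and every point
of $P$ has at most $N^2/K$ distinct distances to $P$, including $0$.}
\end{equation}

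Now let $d\geq4$. For a hyperplane $H$, let $m(H)=|P\cap H|$, and let
$w(H)$ be the number of ordered segments with bisector $H$. The sum
$\sum_Hm(H)w(H)$ counts the triples $(x,p,q)\in P^3$ with $p\neq q$
and $|x-p|=|x-q|$. By (\ref{eq:few}) and Cauchy--Schwarz, it is
$\gx KN^{3d-2}$.

The hyperplanes with $m(H)\leq K^{1/2}N^{d-2}$ contribute
$O(K^{1/2}N^{3d-2})$. For the others, Lemma~\ref{lem:rich} gives
$\sum m(H)^2\lesssim N^{d^2-(d-1)(d-2)}=N^{3d-2}$. Sorting the
segments by orientation and dyadic length, we get
$\sum w(H)^2\lx N^{2d}+T(dN,dN)\lx N^{3d-2}$ from
Lemma~\ref{lem:trap}. So these hyperplanes contribute $\lx N^{3d-2}$,
a contradiction.\qed

\section{Proof of Theorem~\ref{thm:main} for $d=3$\label{sec:3D}}

Assume (\ref{eq:few}) with $d=3$. We shall find many triangles whose
bisectors form few triples, and so contradict Theorem~\ref{thm:tri}.

Put $s=N^{1/7}$, and cover $[0,N]^3$ by $\approx s^9$ disjoint cubes
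of side $s^4$. For such a cube $Z$, let $m_Z(p,q)$ be the number of
points of $P\cap Z$ on the bisector of $pq$. The segment and its
bisector have {\em level} $\mu$ for $Z$ if
$\mu s^4\leq m_Z(p,q)<2\mu s^4$, where $\mu$ is a power of $2$. We
always have $\mu\lesssim s^4$, and we consider only levels
$\mu\geq K^{1/2}$. By Lemma~\ref{lem:rich},
\begin{equation}\label{eq:level}
\mbox{each cube $Z$ has $O(s^{20}/\mu^4)$ planes of level $\mu$.}
\end{equation}

{\bf Plates.} Let $z$ be the center of $Z$. A {\em plate} of $Z$ is a
nonempty set
$$\{p\in P\cap X: js^8\leq|p-z|^2<(j+1)s^8\},$$
where $X$ is one of the cubes and $j$ is an integer. Over all $Z$,
there are $O(s^{21})$ plates. A plate at distance $\gx N$ from $z$
lies in a slab of thickness $\lx s$, so it has $\lx s^9$ points. For
$x\in Z$, the identity
$$|x-p|^2-|x-q|^2=|z-p|^2-|z-q|^2-2(x-z)\cdot(p-q)$$
shows that the squared distances from $x$ to a plate of $Z$ lie in an
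interval of length $O(s^8)$.

Let $\Lambda\lx1$ be a large constant multiple of $N^3/|P|$, and fix
$x\in P$. At most $N^2/(\Lambda s^8)$ intervals $[js^8,(j+1)s^8)$
contain more than $\Lambda s^8/K$ squared distances from $x$. For each
of them, $|x-p|^2$ is within $O(s^8)$ of the interval for $O(Ns^8)$
points $p$. Discard these $O(N^3/\Lambda)$ points, and those within
$N/\Lambda$ of $x$. At least half of $P$ remains. This leaves
$\gx s^{42}$ pairs $(x,p)$, while a plate of $Z$ accounts for
$\lx s^{12}\cdot s^9$ of them, with $x\in Z$ and $p$ in the plate.

It follows that there are $\gx s^{21}$ {\em good} plates: they are at
distance $\gx N$ from $z$, they have $\gx s^9$ points, and
$\gx s^{12}$ points of $P\cap Z$ have $\lx s^8/K$ distances to them.
If $S$ is a subset of a good plate of $Z$ and $|S|\gtrsim s^8$, then
Cauchy--Schwarz for each of these pins gives
\begin{equation}\label{eq:S}
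\sum_{p,q\in S,\ p\neq q}m_Z(p,q)\gx Ks^4|S|^2.
\end{equation}
This remains true when we keep only the pairs of level at least
$K^{1/2}$, which we do from now on.

\smallskip
{\bf Two sides of the triangles.} Consider the $\lx s^{39}$ triples
$(Z,r,p)$ such that $r\neq p$ lie in a common good plate of $Z$. Give
them weight $m_Z(r,p)$. By (\ref{eq:S}), their total weight $\Sigma$
is $\gx Ks^{43}$. Sort them by level and by the dyadic length of $rp$.
Let $G$ be the heaviest class, and let $\mu$ be its level. Then
\begin{equation}\label{eq:G}
Ks^{43}\lx\Sigma\lx\mu s^4|G|,\qquad |G|\lx s^{39}.
\end{equation}
By (\ref{eq:level}), the cube $Z$ and the oriented bisector of $rp$
take $O(s^{29}/\mu^4)$ joint values on $G$. A plane meets $O(s^6)$
cubes. Cauchy--Schwarz and Lemma~\ref{lem:trap} give
$$|G|^2\lesssim\frac{s^{29}}{\mu^4}\big(|G|+s^6\,T(2s^4,2N)\big)
\lx\frac{s^{80}}{\mu^4}.$$
Together with (\ref{eq:G}), this yields $\mu\lx s/K$. Put
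$\alpha=s^{38}/|G|$. Then
\begin{equation}\label{eq:alpha}
\frac1s\lx\alpha\lx\frac\mu{Ks}\lx K^{-2}.
\end{equation}

Partition the unit sphere into $\approx\alpha^{-2}$ regions $\kappa$
of diameter at most $\alpha$ and area $\approx\alpha^2$. A {\em cell}
is a pair $(Z,\kappa)$. It contains the triples $(Z,r,p)\in G$ for
which the direction of $p-r$ is in $\kappa$. There are
$I\approx s^9/\alpha^2$ cells, of average size $\approx\alpha s^{29}$.
So for some $f\gtrsim1$, there are $\gx I/f$ cells of size
$\approx f\alpha s^{29}$.

\smallskip
{\bf The third side.} Take one of these cells. The bisector of $rp$
meets $Z$, so $r$ lies in a fixed slab of thickness $O(\alpha N)$, and
takes $O(\alpha s^{21})$ values. At least half of the triples of the
cell therefore have an $r$ that occurs with $\gtrsim fs^8$ points $p$.
Apply (\ref{eq:S}) to the set of these points $p$, for each such $r$.
We obtain triples $(r,p,q)$, with $(Z,r,p)$ and $(Z,r,q)$ in the cell,
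whose weights $m_Z(p,q)$ add up to $\gx Kf^2\alpha s^{41}$.

The triples with $q$ within distance $1$ of the line $rp$ have total
weight $O(f\alpha s^{29}\cdot s^4\cdot s^8)$, and we discard them. By
pigeonholing, there are a shape $\sigma=(a,u,\theta)$ and a level
$\mu'$ such that $\gx I/f$ of our cells each have
\begin{equation}\label{eq:E}
E\gx Kf^2\alpha s^{37}/\mu'
\end{equation}
triangles $(r,p,q)$ of shape $\sigma$, with $pq$ of level $\mu'$. We
keep only these cells and triangles. Here $|r-p|\approx|r-q|\approx a
\lesssim s^4$ and $|p-q|\approx u$. The distance of $q$ from the line
$rp$ is $\approx\theta u$, so $1\lesssim\theta u\lesssim\alpha s^4$.

We next restrict the shape, using that each triangle lies in a plate.
Given $(Z,r,p)$, there are $\lx\theta u^2s$ choices of $q$. Comparing
with (\ref{eq:E}), we get $\theta u^2\gx s^7/\mu'$. This implies
$\theta s\gx1/\mu'$. Since $\theta u\lesssim\alpha s^4$, it also
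implies $\theta/\alpha\lx\alpha s\mu'\lx\mu\mu'$. Given $(Z,p,q)$,
there are $\lx\theta s^9$ choices of $r$. Summing over all cells, we
get $(I/f)E\mu's^4\lx\theta s^9\Sigma$, and so $\theta s\gx1/\mu$ by
(\ref{eq:G}) and (\ref{eq:E}). With $\Gamma=1+(\theta s)^{-2}$ and
$y=1+\theta/\alpha$, we have shown that
\begin{equation}\label{eq:shape}
\Gamma\lx\min(\mu,\mu')^2,\qquad y\lx\mu\mu',\qquad yu\lesssim s^4.
\end{equation}

{\bf Choosing a cell.} We bound the averages of four quantities over
all $I$ cells.
\begin{itemize}
\item[(a)] The number of planes of level $\mu$ for $Z$ with a normal
in $\kappa$ has average $O(\alpha^2s^{20}/\mu^4)$,
by~(\ref{eq:level}).
\item[(b)] The number of planes of level $\mu'$ for $Z$ with a normal
within $O(\alpha y)$ of $\kappa$ has average
$O(\alpha^2y^2s^{20}/\mu'^4)$. They include the bisectors of the
sides~$pq$.
\item[(c)] The number of segments of level $\mu'$ in good plates of
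$Z$ has average $O(\Sigma/(\mu's^{13}))\lx s^{31}/\mu'$.
\item[(d)] The number $F$ of pairs of distinct triangles of the cell
with the same ordered triple of bisectors has average
$\lx\alpha^2s^{38}\Gamma/y$.
\end{itemize}
To prove (d), note that the sides $rp$ of two such triangles have the
same direction and the same dyadic length. So the triangles are
related by some $g\in\G$. Two of their bisectors form an angle
$\gtrsim\theta$, so $O(s^3/\theta)$ cubes $Z$ meet all three. By
Theorem~\ref{thm:tri}, the average of $F$ is
$$\lx\frac{s^3N^4\Phi(\sigma)}{\theta I}\lesssim\alpha^2s^{34}u\Gamma,$$
and (d) follows from (\ref{eq:shape}). By Markov's inequality, one of
our $\gx I/f$ cells has each of the four quantities $\lx f$ times the
stated bound. Fix this cell.

Apply Lemma~\ref{lem:pencil} to the planes in (a) and (b). By (c), the
number of exceptional triangles is
$\lx s^4f(\alpha s^{29}+s^{31}/\mu')$. This is $o(E)$, because
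$\mu'\lesssim s^4$ and $\alpha\gx1/s$. The bisectors of the other
triangles form $\nu$ triples, where
$$\nu\lx\frac{f^2\alpha^4s^{40}y}{\mu^4\mu'^2}
\left(\frac1{\mu^2}+\frac{y^{1/3}}{\mu^{4/3}\mu'^{2/3}}\right)
\lx\frac{f^2\alpha^4s^{40}y}{\mu^4\mu'^2\,\Gamma}.$$
The second inequality follows from (\ref{eq:shape}), since $y\leq2$ if
$\theta\leq\alpha$, and $\Gamma\lx1$ if $\theta>\alpha$. By
Cauchy--Schwarz,
\begin{equation}\label{eq:last}
E^2\lesssim\nu E+\nu F.
\end{equation}
On the other hand, (\ref{eq:alpha}), (\ref{eq:E}), (\ref{eq:shape}),
and (d) give
$$\frac\nu E\lx\frac{(\alpha s)^3y}{K\mu^4\mu'}\lx K^{-4},\qquad
\frac{\nu F}{E^2}\lx\frac{(\alpha s)^4}{fK^2\mu^4}\lx K^{-6}.$$
Since $K=N^\varepsilon$, this contradicts (\ref{eq:last}) for large
$N$, and Theorem~\ref{thm:main} follows.\qed

\end{document}
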